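# The Mackey formula for Lusztig induction in arbitrary depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mackey formula for parahoric (deep level) Lusztig induction from elliptic twisted Levi subgroups along convex parabolic subgroups. There is no restriction on the depth, the residue field or the representations. This follows from a theorem about all connected linear algebraic groups over finite fields. Replacing $U$ by $UU^-$ in the Deligne–Lusztig variety gives an induction that is independent of choices, is transitive, and satisfies the Mackey formula for every pair of Levi subgroups.

## 1. Introduction

### The problem

Let $G$ be a connected linear algebraic group over $\mathbb F_q$, **not necessarily reductive**, with Frobenius $F$. Let $p$ be the characteristic. A *Levi subgroup* will mean the centralizer of a torus. For a cocharacter $\lambda$, let $L_\lambda$ be its centralizer, let $U_\lambda$ be the subgroup that it contracts to $1$, and put $P_\lambda=L_\lambda U_\lambda$.

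If $L=L_\lambda$ is $F$-stable, then $G^F\times L^F$ acts on $\{g\in G: g^{-1}F(g)\in U_\lambda\}$. The cohomology of this variety defines an induction $R^G_{L,\lambda}$ of class functions, with adjoint ${}^*R^G_{L,\lambda}$. The *Mackey formula* for $F$-stable Levi subgroups $L,M$ is

$$
{}^*R^G_L\circ R^G_M=\sum_{x\in L^F\backslash \mathcal S^F/M^F} R^L_{L\cap{}^xM}\circ{}^*R^{{}^xM}_{L\cap{}^xM}\circ \operatorname{ad}x, \tag{M}
$$

where $\mathcal S=\{x\in G: L\cap{}^xM\text{ contains a maximal torus of }G\}$.

For reductive $G$, the map $R^G_{L,\lambda}$ is classical Lusztig induction. The other main example comes from a reductive group $\mathbf G$ over a local field with residue field $\mathbb F_q$. Take for $G$ a Moy–Prasad quotient $\mathbf G_{y,0}/\mathbf G_{y,r+}$ over the maximal unramified extension. (Passing to perfections does not affect cohomology.) An unramified twisted Levi subgroup whose building contains $y$ gives a Levi subgroup $L$ of $G$, and $R^G_{L,\lambda}$ is Chan's *parahoric Lusztig induction* [Ch].

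In positive depth, (M) is the conjectural Mackey formula discussed in the introduction of [Ch]. Some hypothesis or correction is needed, since it already fails for split tori.

### Previous results

For reductive $G$, Deligne proved (M) for $F$-stable parabolics, and Deligne and Lusztig proved it when $L$ or $M$ is a torus. Bonnafé [Bon] proved it for large $q$, Bonnafé and Michel [BM] for $q>2$, and Taylor [Tay] in further cases. Cotner [Co] has recently proved it for all reductive $G$.

In positive depth, the following cases were known.

- Two maximal tori and a generic character: Lusztig [Lu], Stasinski [Sta], Chan and Ivanov [CI].
- Coxeter tori, with a mild condition on $q$: Dudas and Ivanov [DI], and Ivanov, Nie and Tan [INT].
- Two maximal tori and a split-generic character with a Howe factorization; also one maximal torus against a generic representation of a Levi subgroup: Chan [Ch].
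- All characters of elliptic maximal tori, for convex Borel subgroups: Liu, Nie and Yu [LNY].

Takaya [Tak] computed the induction of generic representations along convex parabolics. To my knowledge, every previous result in positive depth requires a maximal torus or a genericity hypothesis.

### New results

Define $R_L^G$ in the same way as $R^G_{L,\lambda}$, but using the variety

$$\{g\in G:\ g^{-1}F(g)\in U_\lambda U_{-\lambda}\}.$$

Let $S_L$ be the maximal central torus of $L$. The nonzero weights of $S_L$ on $\operatorname{Lie}G$ define a hyperplane arrangement in $X_*(S_L)\otimes\mathbb R$, preserved by $F$. We have $L_\lambda=L$ exactly when $\lambda$ lies in a chamber; call such $\lambda$ *generic*.

Let $\mathcal H_i$ be the set of hyperplanes separating $\lambda$ from at least one of $F\lambda,\dots,F^i\lambda$. Call $\lambda$ *convex* if each $\mathcal H_i$ is the set of hyperplanes separating $\lambda$ from some generic $\mu_i$, and $\mathcal H_i$ contains every hyperplane for large $i$. This is modelled on the convex elements of Ivanov and Nie [IN]. Call $L$ *elliptic* if it is the centralizer of an $F$-stable torus whose split part is central in $G$.

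**Theorem A.** *Let $G$ be any connected linear algebraic group over $\mathbb F_q$.*

1. *$R_L^G$ is independent of $\lambda$, and $R_L^G\circ R_{L'}^L=R_{L'}^G$.*
2. *These maps satisfy (M) for all $F$-stable Levi subgroups $L$ and $M$.*
3. *$R^G_{L,\lambda}=R^G_L$ if $\lambda$ is convex or $G$ is reductive. Every elliptic $L$ admits a convex $\lambda$.*

**Corollary B.** *If $L=L_\lambda$ and $M=L_\mu$ with $\lambda,\mu$ convex, then*

$$
{}^*R^G_{L,\lambda}\circ R^G_{M,\mu}=\sum_{x\in L^F\backslash \mathcal S^F/M^F} R^L_{L\cap{}^xM,\,{}^x\mu}\circ{}^*R^{{}^xM}_{L\cap{}^xM,\,\lambda}\circ \operatorname{ad}x .
$$

*In particular, parahoric Lusztig induction along convex parabolics satisfies the Mackey formula in every depth, for all $p$ and $q$, on all representations.*

For reductive $G$, Theorem A recovers Cotner's theorem. The new content is the non-reductive case. There I make no claim about the uncorrected map $R^G_{L,\lambda}$ when $\lambda$ is not convex.

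### Method

The starting point is Weissman's treatment of averaging over unipotent radicals [W, §5]. He attaches these operators to the facets of a hyperplane arrangement and shows that, in depth zero, they satisfy the Kapranov–Schechtman axioms. They are *transitive* along collinear triples (a proof joint with Fintzen) and *invertible* between opposite facets. He notes that invertibility fails in positive depth.

We insert these operators into Deligne–Lusztig varieties. Transitivity survives (Lemma 1). We build the operator between opposite chambers into the definition of $R_L^G$, and show that it leaves only boundedly many central characters (Corollary 8). This bound replaces invertibility. For convex $\lambda$, transitivity shows that a power of Frobenius produces the same operator automatically.

Several other ideas are borrowed. Crisp, Meir and Onn [CMO] used two opposite unipotent subgroups to modify Harish-Chandra induction. Cotner [Co] uses base change in the reductive case. Recovering a character from regular elements is a method of Henniart and of Chan and Oi [CO]. The reduction in Proposition 7 is of Kirillov–Duflo type and follows Boyarchenko [Bo] in characteristic $p$.

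## 2. Words

Subgroups are closed and reduced. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. We use three standard facts; see [CGP, §2.1] for the first two.

- If $\lambda$ normalizes a connected solvable subgroup $B$, then multiplication gives
$$(B\cap U_\lambda)\times(B\cap L_\lambda)\times(B\cap U_{-\lambda})\cong B.\tag{2.1}$$
- A subgroup of $U_\lambda$ normalized by $\lambda$ is connected, hence is an affine space.
- An element $g$ of a connected group lies in the connected centralizer of its semisimple part $g_s$.

For an automorphism $\tau$ of finite order of a variety $X$, let $\operatorname{Lef}(\tau,X)$ be its alternating trace on $H_c^*(X)$. It is an integer. It equals $\operatorname{Lef}(\tau_u,X^{\tau_s})$, where $\tau_u$ and $\tau_s$ are the $p$-part and $p'$-part of $\tau$ [DL, 3.2, 3.3]. It is unchanged by an equivariant *affine fibration*, meaning a surjective morphism whose fibres are affine spaces of a fixed dimension [DM, Ch. 10]. This includes bijective morphisms.

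Fix an $F$-stable Levi subgroup $L$. A *letter* is a subgroup normalized by $L$ and contained in $U_\lambda$ for some generic $\lambda$. A *word* is a sequence $\mathbf K=(K_1,\dots,K_n)$ of letters. We also write $\mathbf K$ for $\prod K_i$, and $|a|=a_1\cdots a_n$ for $a\in\mathbf K$. Put

$$Y(\mathbf K)=\{(y,a)\in G\times\mathbf K:\ y^{-1}F(y)=|a|\}.$$

An element $(g,l)\in G^F\times L^F$ acts by $(y,a)\mapsto(gyl^{-1},{}^la)$. Let $\Lambda_{\mathbf K}(g,l)$ be its Lefschetz number, and define the adjoint maps

$$
R_{\mathbf K}f(g)=\frac1{|L^F|}\sum_{l\in L^F}\Lambda_{\mathbf K}(g,l)f(l),\qquad
{}^*R_{\mathbf K}f(l)=\frac1{|G^F|}\sum_{g\in G^F}\Lambda_{\mathbf K}(g,l)f(g).
$$

Both preserve virtual characters. The word $(U_\lambda)$ gives $R^G_{L,\lambda}$, and $(U_\lambda,U_{-\lambda})$ gives $R_L^G$.

A word is *full* if it has consecutive letters $U_\lambda,U_{-\lambda}$ for some generic $\lambda$. If $H\supset S_L$ is connected and $F$-stable, then $\mathbf K\cap H$ is a word for $(H,L\cap H)$, and it is full if $\mathbf K$ is.

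**Lemma 1 (transitivity).** *Let $\lambda_1,\lambda_2,\lambda_3$ be generic. Suppose that no hyperplane separates $\lambda_2$ from both $\lambda_1$ and $\lambda_3$. Then replacing consecutive letters $U_{\lambda_1},U_{\lambda_2},U_{\lambda_3}$ by $U_{\lambda_1},U_{\lambda_3}$ does not change $\Lambda_{\mathbf K}$.*

*Proof.* By (2.1), an element of $U_{\lambda_2}$ is uniquely $u'u''$ with $u'\in U_{\lambda_2}\cap U_{\lambda_1}$ and $u''\in U_{\lambda_2}\cap U_{-\lambda_1}$. The weights of the latter group are positive on $\lambda_3$, so $u''\in U_{\lambda_3}$. The map $(u_1,u'u'',u_3)\mapsto(u_1u',u''u_3)$ is an $L$-equivariant affine fibration that preserves the product. ∎

Write $\mathbf K^{(d)}$ for the concatenation $(\mathbf K,F\mathbf K,\dots,F^{d-1}\mathbf K)$.

**Lemma 2.** *If $\lambda$ is convex, then for all large $d$ the moves of Lemma 1 and their inverses turn $(U_\lambda)^{(d)}$ into a full word. If $L$ is elliptic, a convex $\lambda$ exists.*

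*Proof.* We show by induction that $(U_\lambda,\dots,U_{F^i\lambda})$ can be turned into a word beginning with $U_\lambda,U_{\mu_i}$. This is clear for $i=1$.

Apply $F$ to the case $i$. The word for $i+1$ then becomes $(U_\lambda,U_{F\lambda},U_{F\mu_i},\dots)$. The hyperplanes separating $F\lambda$ from $\mu_{i+1}$ form the set $\mathcal H_{i+1}\smallsetminus\mathcal H_1$. This lies in $F\mathcal H_i$, the set separating $F\lambda$ from $F\mu_i$. So we may insert $U_{\mu_{i+1}}$ after $U_{F\lambda}$. Since $\mathcal H_1\subset\mathcal H_{i+1}$, we may then delete $U_{F\lambda}$. This completes the induction, and $U_{\mu_i}=U_{-\lambda}$ for large $i$.

For existence we use eigenspaces, as in [HN]. Let $L=Z_G(S)$ with the split part of $S$ central. On $X_*(S)\otimes\mathbb R$ we have $F=q\phi$ with $\phi$ of finite order, and all weights vanish on the fixed space of $\phi$. Decompose its invariant complement as $V_1\oplus\dots\oplus V_r$, where $\phi$ has eigenvalues $e^{\pm\sqrt{-1}\,\vartheta_j}$ on $V_j$ and $0<\vartheta_j\le\pi$.

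Choose $v_j\in V_j$ so that no weight nonzero on $V_j$ vanishes on any $\phi^kv_j$. Put $v_{j,i}=\phi^iv_j$ if $i\vartheta_j<\pi$, and $v_{j,i}=-v_j$ otherwise. For small $\delta>0$ set

$$\lambda=\sum_j\delta^jv_j,\qquad \mu_i=\sum_j\delta^jv_{j,i}.$$

The signs of a nonzero weight $\alpha$ on $\phi^k\lambda$ and $\mu_i$ are decided by the first $V_j$ on which $\alpha$ is nonzero. There $\alpha(\phi^kv_j)=c\cos(k\vartheta_j+c')$. For $0\le k\le i$, this sequence changes sign at most once if $i\vartheta_j<\pi$, and at least once otherwise. Hence lattice points in the chambers of $\lambda$ and $\mu_i$ have the required properties. ∎

**Lemma 3 (base change).** *Let $d\ne p$ be a prime not dividing $|G^F|$. Let $\Lambda'$ be the function attached to $\mathbf K^{(d)}$ and the Frobenius $F^d$. Then $\Lambda'\equiv\Lambda_{\mathbf K}\pmod d$ on $G^F\times L^F$.*

*Proof.* Let
$$X=\{(y_i,a_i)_{i\in\mathbb Z/d}\in(G\times\mathbf K)^d:\ y_i^{-1}F(y_{i+1})=|a_i|\}.$$
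Sending a point to $(y_0,a_0,Fa_1,\dots,F^{d-1}a_{d-1})$ gives a $G^F\times L^F$-equivariant bijective morphism onto the variety defining $\Lambda'$. The cyclic shift $\gamma$ of $X$ commutes with each $\tau\in G^F\times L^F$, and $X^\gamma=Y(\mathbf K)$. The eigenvalues of $\gamma$ on cohomology are $d$-th roots of unity, and the orders of $\tau$ and $\gamma$ are coprime. Therefore
$$\operatorname{Lef}(\tau,X)\equiv\operatorname{Lef}(\tau\gamma,X)=\operatorname{Lef}(\tau,X^\gamma)\pmod d.\qquad∎$$

Call $l\in L^F$ *regular* if $Z_G(l_s)^\circ\subset L$.

**Lemma 4 (character formula).**

(a) *If $l$ is regular, then ${}^*R_{\mathbf K}f(l)=f(l)$.*

(b) *Let $su\in G^F$ be a Jordan decomposition, and put $H=Z_G(s)^\circ$. Then*
$$
R_{\mathbf K}f(su)=\sum_{\substack{x\in G^F/L^F\\ s\in{}^xL}}\ \frac1{|H^F|}\sum_{\substack{v\in(H\cap{}^xL)^F\\ v\text{ unipotent}}}\Lambda_{{}^x\mathbf K\cap H}(u,v)\,({}^xf)(sv).
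$$

*Proof.* Let $tv\in L^F$ be a Jordan decomposition. A point $(y,a)$ is fixed by $(s,t)$ exactly when ${}^yt=s$ and ${}^ta=a$. The centralizer of $t$ in each letter is connected, so $|a|\in Z_G(t)^\circ$. By Lang's theorem, $y\in xZ_G(t)^\circ$ for some $x\in G^F$ with ${}^xt=s$.

The fixed locus is thus a disjoint union of varieties $Y({}^x\mathbf K\cap H)$, indexed by such $x$ modulo $Z_G(t)^{\circ F}$. The element $(u,v)$ preserves each piece and acts on it as $(u,{}^xv)$. Summing over $tv$ gives (b).

If $l=tv$ is regular, then $a=1$ on the fixed locus. Hence $\Lambda_{\mathbf K}(g,l)=\#\{x\in G^F:{}^xl=g\}$, which gives (a). ∎

## 3. Local systems and exponents

The notation $H_c^*\ne0$ means nonvanishing in some degree. We write $\mathcal E(f(z))$ for the pullback of a sheaf $\mathcal E$ along $z\mapsto f(z)$. A rank one local system $\xi$ on a group is *multiplicative* if $\xi(zz')\cong\xi(z)\otimes\xi(z')$. Two standard principles are used repeatedly.

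- **(F)** If $H_c^*(X,\mathcal E)\ne0$, then every morphism $X\to X'$ has a fibre on which $\mathcal E$ has nonzero $H_c^*$.
- **(V)** A multiplicative local system on a group $D$ has zero $H_c^*$ unless it is trivial on $D^\circ$.

Let $H$ be connected and $F$-stable, with Lang map $\wp(h)=h^{-1}F(h)$. For a representation $\pi$ of $H^F$, put
$$\mathcal E_\pi=\operatorname{Hom}_{H^F}(\pi,\wp_*\overline{\mathbb Q}_\ell).$$
This local system on $H$ determines $\pi$.

Call a linear character $\psi$ of $H^F$ *geometric* if $\mathcal E_\psi$ is multiplicative. Every $F$-stable multiplicative local system arises in this way. Its normalized Frobenius trace function is $\psi$, up to an inversion fixed by convention. If $H$ is commutative, all characters are geometric.

We need the following facts about a connected unipotent group $Z$ [Bo, §7 and Appendix A].

- **(S1)** The multiplicative local systems on $Z$ are classified by a perfect algebraic group $Z^*$, the Serre dual. Algebraic actions on $Z$ induce algebraic actions on $Z^*$. If $Z$ is commutative, then $Z^*$ is connected of dimension $\dim Z$.
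- **(S2)** Let $Z\subset Z_1$ be connected normal subgroups of a connected unipotent group $N$, with $[N,Z_1]\subset Z$. Let $\xi\in Z^*$ be $N$-invariant. Then $\xi([n,z])$ descends to a family of multiplicative local systems on $Z_1/Z$, classified by a homomorphism $\varphi:N/Z\to(Z_1/Z)^*$ of perfect groups.
- **(S3)** Let $Z_2\supset Z$ be connected unipotent with $[Z_2,Z_2]\subset Z$. If $\xi\in Z^*$ and $\xi([z,z'])$ is trivial on $Z_2\times Z_2$, then $\xi$ extends to a multiplicative local system on $Z_2$.

**Lemma 5.** *Let $S$ be an $F$-stable central torus of $L$, and let $\pi$ be an irreducible representation of $G^F$. If $S^F$ acts by $\chi$ on a constituent of ${}^*R_{\mathbf K}\pi$, then*
$$H_c^*\big(S\times\mathbf K,\ \mathcal E_\pi(s|a|)\otimes\mathcal E_{\chi^{-1}}(s)\big)\ne0 .$$

*Proof.* This cohomology is the multiplicity space of $\pi\otimes\chi^{-1}$ in the cohomology of the $G^F\times S^F$-torsor
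$$\{(y,t,a)\in G\times S\times\mathbf K:\ \wp(y)=\wp(t)|a|\}.$$
The map $(y,t,a)\mapsto((yt^{-1},{}^{F(t)}a),t)$ identifies the torsor equivariantly with $Y(\mathbf K)\times S$. Translations act trivially on $H_c^*(S)$, and $\pi\otimes\chi^{-1}$ occurs in $H_c^*(Y(\mathbf K))$ by hypothesis. ∎

A *pair* in a connected group $H$ is a torus $S_1\subset H$ with a multiplicative local system $\kappa$ on it. Call $\lambda\in X_*(S_1)$ *adapted* if $Z_H(\lambda)=Z_H(S_1)$. When working in $H$, we form $U_\lambda$ and $P_\lambda$ inside $H$.

**Definition.** A pair $(S_1,\kappa)$ is an *exponent* of a sheaf $\mathcal E$ on $H$ if, for some adapted $\lambda$ and some $x,y\in H$,
$$H_c^*\big(U_\lambda\times S_1\times U_{-\lambda},\ \mathcal E(x\,usv\,y)\otimes\kappa(s)\big)\ne0. \tag{3.1}$$

The torus $S_1$ need not be $F$-stable. If the word in Lemma 5 is full, then $(S,\mathcal E_{\chi^{-1}})$ is an exponent of $\mathcal E_\pi$. To see this, move $s$ between the two opposite letters by conjugating the earlier letters, and fix all other letters using (F).

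## 4. Bounding the exponents

Fix $G$ and $S=S_L$. Let $w$ be the order of the Weyl group of $G$, and put $\varepsilon=1/(10w^2)$.

Write $(S_1,\kappa)\preceq(A,\theta)$ if some $m\in G$ satisfies ${}^mS_1\subset A$ and $\kappa\cong(\operatorname{ad}m)^*\theta$. Any two embeddings of $S_1$ in a maximal torus by conjugation differ by an element of the Weyl group. So, for given $S_1$ and $(A,\theta)$, at most $w$ local systems $\kappa$ satisfy this relation.

Call a torus of $G$ *good* if it is maximal or is generated by $G$-conjugates of $S$. Good tori form finitely many conjugacy classes. Call $F$ *large* for $S$ if $q>9$ and the following holds:

> For every $F$-stable good torus $A$ and every nonzero weight $\alpha$ of $A$ on $\operatorname{Lie}G$, each fibre of $\alpha|_{A^F}$ has at most $\varepsilon|A^F|/\dim G$ elements.

**Every sufficiently high power of $F$ is large.** Indeed, $\ker\alpha\cap A^F=D^F$, where $D$ is the intersection of the kernels of the Galois conjugates of $\alpha$. These conjugates are again weights. So $|D/D^\circ|$ is bounded by a constant $c$ that depends only on $(G,S)$ over $\overline{\mathbb F}_q$. Hence $[A^F:D^F]\ge(q-1)/c$.

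We also use a consequence of the Cauchy–Schwarz inequality. Suppose $f$ is a linear combination of at most $n$ characters of a finite abelian group, and $E$ is a subset of density at most $\varepsilon$. Then
$$\|f\,1_E\|^2\le n\varepsilon\|f\|^2. \tag{4.1}$$

Finally, let $\bar H$ be connected reductive, with $q>9$. The group $\bar H_{\rm sc}^F$ is perfect and has trivial Schur multiplier [Ste]. Its map to $\bar H^F$ has kernel and cokernel of order prime to $p$. So $\bar H^F$ has no nontrivial $p$-group quotient, and its Schur multiplier has order prime to $p$.

For the rest of this section, $F$ is large. We let $H\subset G$ be connected and $F$-stable, with unipotent radical $N$ and reductive quotient $\bar H$, and we let $\pi$ be an irreducible representation of $H^F$.

**Lemma 6.** *Suppose that the maximal tori of $H$ are good and that $\pi|_{N^F}$ is isotypic. Then there is a pair $(A,\theta)$ with the following property. If $(S_1,\kappa)$ is a pair in $H$ and*
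$$H_c^*\big(U_\lambda\times S_1,\ \mathcal E_\pi(x\,us\,y)\otimes\kappa(s)\big)\ne0 \tag{4.2}$$
*for some adapted $\lambda$ and $x,y\in H$, then $(S_1,\kappa)\preceq(A,\theta)$. By (F), this applies to every exponent of $\mathcal E_\pi$.*

*Proof.* **Step 1: $\pi$ is nonzero on a regular element.** Let $\rho$ be the irreducible constituent of $\pi|_{N^F}$. The obstruction to extending $\rho$ to $H^F$ has $p$-power order, so it vanishes. Thus $\pi=\omega\otimes\bar\pi$, where $\omega$ extends $\rho$ and $\bar\pi$ is an irreducible representation of $\bar H^F$ [Is, Chs. 6 and 11].

By [DL, 7.7], $\bar\pi$ occurs in a Deligne–Lusztig character of some $F$-stable maximal torus $\bar A$. Lift it to an $F$-stable maximal torus $A$ of $H$, and identify $A^F$ with $\bar A^F$. On elements $t$ that are regular in $\bar H$, we have
$$\bar\pi(t)=\sum_\chi\langle\bar\pi,R_{\bar A}^{\bar H}\chi\rangle\chi(t)$$
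by [DL, 7.6]. This sum is nonzero and has at most $w$ terms [DL, 6.3].

By (4.1) and largeness, $\bar\pi(t)\ne0$ for some $t\in A^F$ on which no nonzero weight is trivial. Then $Z_H(t)^\circ$ equals $C:=Z_H(A)$.

The operators $\omega(tn)$, for $n\in N^F$, span a full matrix algebra, so one of them has nonzero trace. The semisimple part of $tn$ is $N^F$-conjugate to $t$. Hence $\pi(c)\ne0$ for some $c\in C^F$ with $c_s=t$.

**Step 2: the choice of $\theta$.** Let $B\supset CN$ be a Borel subgroup of $H$. Let $\mathbf K$ be a word for $(H,C)$ whose letters are the groups $K_\nu=B\cap U_\nu$, one for each chamber $\nu$. By Lemma 4(a), ${}^*R_{\mathbf K}\pi^\vee\ne0$. Lemma 5 therefore gives a multiplicative local system $\theta$ on $A$ with
$$H_c^*\big(A\times\mathbf K,\ \mathcal E_{\pi^\vee}(t|a|)\otimes\theta^{-1}(t)\big)\ne0. \tag{4.3}$$

**Step 3: removing $\pi$ and $F$.** The quotient of $H\times H$ by the diagonal $H^F$ is
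$$\{(h,y_1,y_2):\ y_1F(h)=hy_2\},$$
via $h=g_1^{-1}g_2$ and $y_i=\wp(g_i)$. The direct image of its constant sheaf under $(y_1,y_2)$ contains $\mathcal E_{\pi^\vee}\boxtimes\mathcal E_\pi$ as a summand.

Combine (4.2) and (4.3) by the Künneth formula, and fix $h$ using (F). We obtain $x_1,x_2\in H$ such that $\theta^{-1}\boxtimes\kappa$ has nonzero cohomology on
$$\{(t,a,e)\in A\times\mathbf K\times U_\lambda S_1:\ t|a|\,x_1=x_2\,e\}. \tag{4.4}$$
Here and below, $\theta$ and $\kappa$ are pulled back through the projections to their tori.

**Step 4: comparison.** The group $P_\lambda N$ is parabolic, so $B\cap{}^{x_1}(P_\lambda N)$ contains a maximal torus of $H$. By conjugacy of maximal tori in $B$ and in $P_\lambda N$, there is $m\in Bx_1P_\lambda$ with ${}^mS_1\subset A$.

Choose a chamber $\nu$ whose closure contains $-{}^m\lambda$. Then $CU_{-\nu}\subset{}^mP_\lambda$. Applying (2.1) to $B$ gives
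$$Bx_1P_\lambda=K_\nu\,m\,P_\lambda .$$

In (4.4), move $t$ next to the letter $K_\nu$ and fix all other letters using (F). We obtain $x_1'\in Bx_1$ and $x_2'\in H$ such that $\theta^{-1}\boxtimes\kappa$ has nonzero cohomology on
$$\{(b,e)\in AK_\nu\times U_\lambda S_1:\ bx_1'=x_2'e\}.$$
This is a coset of the subgroup $D=\{(b,e):bx_1'=x_1'e\}$. By (V), $\theta^{-1}\boxtimes\kappa$ is trivial on $D^\circ$.

Write $x_1'=kmz$ with $k\in K_\nu$ and $z\in P_\lambda$. Then $D$ contains the torus $\{({}^{km}s,\ z^{-1}sz):s\in S_1\}$. On this torus the local system is $(\operatorname{ad}m)^*\theta^{-1}\otimes\kappa$, which must therefore be trivial. ∎

The next proposition is where the two opposite letters are essential.

**Proposition 7.** *For every $H$ and $\pi$ there is a pair $(A,\theta)$ such that $(S_1,\kappa)\preceq(A,\theta)$ whenever $(S_1,\kappa)$ is an exponent of $\mathcal E_\pi$ and $S_1$ is $G$-conjugate to $S$.*

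*Proof.* We use induction on $\dim H$, beginning with a general observation.

Let $i:H_1\hookrightarrow H$ be a connected $F$-stable subgroup, and let $\pi_1$ be a constituent of $\pi|_{H_1^F}$. Then
$$\text{every exponent of }\mathcal E_\pi\text{ is an exponent of }i_!\mathcal E_{\pi_1}. \tag{4.5}$$
Indeed, (3.1) implies that $\pi_1$ occurs in the cohomology of $\{(g,u,s,v):\wp(g)=xusvy\}$ with coefficients in $\kappa$. Apply (F) to the $\pi_1$-isotypic part and the $H_1^F$-invariant map $g\mapsto H_1g$. On the fibre $g=hg_0$, with $h\in H_1$, the equation reads $\wp(h)=g_0x\,usv\,yF(g_0)^{-1}$. This proves (4.5).

**Reduction to good maximal tori.** Let $H_1$ be generated by the $G$-conjugates of $S$ contained in $H$. It is connected, normal and $F$-stable. If $S_1$ is one of these conjugates and $\lambda\in X_*(S_1)$, then $U_{\pm\lambda}\subset H_1$, because $\lambda$ is trivial in $H/H_1$. Since $x\,usv\,y={}^x(usv)\,xy$, (4.5) shows that each relevant exponent of $\mathcal E_\pi$ is conjugate to an exponent of $\mathcal E_{\pi_1}$. If $H_1\ne H$, we are done by induction.

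So assume $H_1=H$. Let $A$ be a maximal torus of $H$, and let $A'$ be generated by the $G$-conjugates of $S$ in $A$. Then $A'$ is stable under the Weyl group of $H$, and its normal closure is $H$. Its image in $\bar H$ acts nontrivially on every simple factor, so it contains the images of all coroots. It also surjects onto $\bar H/[\bar H,\bar H]$. Hence $A'=A$, and $A$ is good.

Now choose $(Z,\psi)$, with $\dim Z$ maximal, such that:

- $Z\subset N$ is connected, $F$-stable and normal in $H$;
- $\psi$ is a geometric character of $Z^F$ occurring in $\pi$.

Put $\xi=\mathcal E_\psi$.

**Case 1: $\xi$ is not $H$-invariant.** Let $H_1$ now be the identity component of the stabilizer of $\xi$. By (S1), it is a proper closed $F$-stable subgroup containing $Z$. Choose $\pi_1$ in the $\psi$-isotypic subspace of $\pi$. By induction, it suffices to show that every exponent $(S_1,\kappa)$ of $i_!\mathcal E_{\pi_1}$ is conjugate to an exponent of $\mathcal E_{\pi_1}$.

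We first show that, for each $h\in H_1$,
$$\mathcal E_{\pi_1}(zh),\text{ as a sheaf in }z\in Z,\text{ is a sum of copies of }\xi. \tag{4.6}$$
Write $h=\wp(g_0)$ with $g_0\in H_1$. Then $\wp(zg_0)=g_0^{-1}\wp(z)g_0\,h$. So $\mathcal E_{\pi_1}(g_0^{-1}zg_0\,h)$ is the local system attached to $\pi_1|_{Z^F}$, which is a sum of copies of $\xi$. Since $g_0$ fixes $\xi$, (4.6) follows.

The cohomology (3.1) for $i_!\mathcal E_{\pi_1}$ is computed on
$$\{(u,b)\in U_\lambda\times S_1U_{-\lambda}:\ xuby\in H_1\}.$$
Apply (F) to the map $(u,b)\mapsto(xu)^{-1}H_1=byH_1$. The fibre through a point $(u_0,b_0)$ is
$$u_0(U_\lambda\cap H')\times(S_1U_{-\lambda}\cap H')b_0,\qquad H'=(xu_0)^{-1}H_1(xu_0).$$
After conjugating $(S_1,\kappa,\lambda)$ by $xu_0$, we therefore have, for some $h\in H_1$,
$$H_c^*\big((U_\lambda\cap H_1)\times(S_1U_{-\lambda}\cap H_1),\ \mathcal E_{\pi_1}(ubh)\otimes\kappa(b)\big)\ne0. \tag{4.7}$$

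The connected group $Z\cap U_\lambda$ acts by left translation on $u$. By (4.6), the sheaf in (4.7) restricts to a sum of copies of $\xi$ on each orbit. So (F) and (V) show that $\xi$ is trivial on $Z\cap U_\lambda$. Translating $b$ instead, and using that $u\in H_1$ fixes $\xi$, shows that $\xi$ is trivial on $Z\cap U_{-\lambda}$.

By (2.1), $\xi$ is therefore pulled back through the projection $Z\to Z\cap L_\lambda$. This projection is invariant under conjugation by $S_1$. So $S_1$ fixes $\xi$, and $S_1\subset H_1$. Now (4.7) says exactly that $(S_1,\kappa)$ is an exponent of $\mathcal E_{\pi_1}$.

**Case 2: $\xi$ is $H$-invariant.** Then $Z^F$ acts on $\pi$ by $\psi$. We show that $\pi|_{N^F}$ is isotypic, so that Lemma 6 applies.

Let $Z_1/Z$ be the connected centre of $N/Z$, and let $\varphi$ be as in (S2). Its kernel is stable under $H$ and $F$. Put $Z_2/Z=(\ker\varphi\cap Z_1/Z)^\circ$.

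By (S3), $\xi$ extends to $Z_2$. The extensions form a torsor under the connected group $(Z_2/Z)^*$, so one of them is $F$-stable by Lang's theorem. Thus $\psi$ has a geometric extension to $Z_2^F$. Every irreducible representation of $Z_2^F$ above $\psi$ is a twist of this extension by a character of $(Z_2/Z)^F$, and is therefore geometric. One of them occurs in $\pi$, so $Z_2=Z$ by maximality.

A nontrivial connected normal subgroup of a connected unipotent group meets the centre in positive dimension. Hence $\ker\varphi$ is finite. Comparing dimensions gives $N=Z_1$, so $N/Z$ is commutative. Being connected, $H$ fixes $\ker\varphi$ pointwise.

Let $J=\{n\in N^F:\psi([n,n'])=1\text{ for all }n'\in N^F\}$. For $n\in N^F$, the trace function of $\varphi(n)$ is $n'\mapsto\psi([n,n'])^{\pm1}$. So $J/Z^F\subset\ker\varphi$.

The group $N^F/\ker\psi$ has nilpotence class at most two and centre $J/\ker\psi$. Its irreducible characters above $\psi$ vanish off the centre, so they are determined by their central characters.

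The group $\bar H^F$ acts on this centre. It acts trivially on both $Z^F/\ker\psi$ and $J/Z^F$, so it acts through a $p$-group, and hence trivially. Thus $H^F$ fixes every irreducible character of $N^F$ above $\psi$. By Clifford's theorem, $\pi|_{N^F}$ is isotypic. ∎

**Corollary 8.** *Let $F$ be large for $S=S_L$, and let $\mathbf K$ be a full word for $(G,L)$. Let $H\supset S$ be connected and $F$-stable, and let $\pi$ be an irreducible representation of $H^F$. Then ${}^*R_{\mathbf K\cap H}\pi$ involves at most $w$ characters of $S^F$.*

*If $H=G$ is reductive, the same holds for every word having a letter $U_\lambda$.*

*Proof.* Combine Lemma 5 with Proposition 7. In the reductive case, Lemma 5 and (F) give (4.2), and Lemma 6 applies directly. ∎

## 5. Proof of Theorem A

Suppose $F$ is large for $S=S_L$, and let $l\in L^F$. Choose a maximal torus of $L$ containing $l_s$. For $s\in S^F$, the element $sl$ is regular unless $\alpha(s)=\alpha(l_s)^{-1}$ for some weight $\alpha$ of this torus that is nonzero on $S$. So the non-regular elements have density at most $\varepsilon$ in each coset of $S^F$.

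Let $f$ be a class function on $L^F$ involving at most $n$ characters of $S^F$. Applying (4.1) on each coset gives
$$\|f\,1_{\text{non-regular}}\|^2\le n\varepsilon\|f\|^2. \tag{5.1}$$

### Independence and comparison

Call a word *admissible* if it is full, or if $G$ is reductive and it has a letter $U_\lambda$.

Let $F$ be large, let $\mathbf K,\mathbf K'$ be admissible, and let $\pi$ be irreducible. The function ${}^*R_{\mathbf K}\pi-{}^*R_{\mathbf K'}\pi$ involves at most $2w$ characters of $S^F$, by Corollary 8. It vanishes on regular elements, by Lemma 4(a). So it is zero by (5.1), and $\Lambda_{\mathbf K}=\Lambda_{\mathbf K'}$.

Now let $F$ be arbitrary. Let $\mathbf K$ be admissible, or equal to $(U_\lambda)$ with $\lambda$ convex. For large $d$, the word $\mathbf K^{(d)}$ is admissible or can be made so by Lemma 2. By Lemma 3 and the previous paragraph, the integers $\Lambda_{\mathbf K}(g,l)$ for any two such words are congruent modulo every large prime. They are therefore equal.

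This proves the independence in part 1 and, with Lemma 2, all of part 3. Write $\Lambda_L^G$ for the common function.

### Transitivity

Let $L=L_\lambda$ and $L'=Z_L(\mu)$, and put $V^\pm=U_{\pm\mu}\cap L$. For large $n$ we have $V^\pm U_{\pm\lambda}=U_{\pm(n\lambda+\mu)}$, and $n\lambda+\mu$ has centralizer $L'$.

Suppose that $\wp(g)\in U_\lambda U_{-\lambda}$, and that $l\in L$ satisfies $\wp(l)\in V^+V^-$. Then
$$\wp(gl)=\wp(l)\cdot F(l)^{-1}\wp(g)F(l)\in V^+V^-U_\lambda U_{-\lambda}=U_{n\lambda+\mu}U_{-n\lambda-\mu}.$$
By Lang's theorem for $L$, the map $(g,l)\mapsto gl$ is a bijective morphism from the product of the first two varieties, modulo $L^F$, onto the variety defining $R_{L'}^G$. The Künneth formula completes part 1.

### The Mackey formula for large $F$

Let $F$ be large for both $S_L$ and $S_M$. Let $\sigma$ be an irreducible character of $M^F$, and let $\Delta$ be the difference of the two sides of (M), applied to $\sigma$.

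**Step 1: $R_M^G\sigma$ has at most $4w$ constituents.** For a class function $f$ on $G^F$, let $rf$ be its restriction to the regular elements of $M^F$, extended by zero.

If $x^{-1}gx$ is regular in $M^F$, then ${}^xM$ contains a fixed maximal torus of $Z_G(g_s)^\circ$. At most $w$ cosets $xM$ have this property. Hence $\|rf\|^2\le w\|f\|^2$.

Let $\pi$ be irreducible. Lemma 4(a), Corollary 8 and (5.1) give
$$\|{}^*R_M^G\pi-r\pi\|^2\le\frac{w\varepsilon}{1-w\varepsilon}\,\|r\pi\|^2\le\frac19 .$$
If the integer $\langle\sigma,{}^*R_M^G\pi\rangle$ is nonzero, it follows that $|\langle r^*\sigma,\pi\rangle|>1/2$, where $r^*$ is the adjoint of $r$. Since $\|r^*\sigma\|^2\le w$, there are at most $4w$ such $\pi$.

**Step 2: $\Delta$ involves at most $5w^2$ characters of $S_L^F$.** The left side of (M) involves at most $4w^2$, by Step 1 and Corollary 8.

By conjugacy of maximal tori, $L\backslash\mathcal S/M$ is a set of double cosets in the Weyl group. Each $F$-stable double coset contains exactly one $(L^F,M^F)$-double coset of rational points, because $L\cap{}^xM$ is connected. So the right side has at most $w$ terms.

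For $x\in\mathcal S^F$ we have $S_L\subset{}^xM$, so Corollary 8 applies with $H={}^xM$. Induction inside $L$ preserves the action of the central subgroup $S_L^F$. Thus each term involves at most $w$ characters.

**Step 3: $\Delta$ vanishes on regular elements.** Let $su\in L^F$ be regular, so that $H=Z_G(s)^\circ=Z_L(s)^\circ$. Fix a full word $\mathbf K$ for $(G,M)$. By Lemma 4, the left side of (M), evaluated at $su$, is
$$
\sum_{\substack{x\in G^F/M^F\\ s\in{}^xM}}\frac1{|H^F|}\sum_{\substack{v\in(H\cap{}^xM)^F\\ v\text{ unipotent}}}\Lambda_{{}^x\mathbf K\cap H}(u,v)\,({}^x\sigma)(sv). \tag{5.2}
$$
Every $x$ in this sum lies in $\mathcal S^F$, because a maximal torus of ${}^xM$ through $s$ lies in $H\subset L$.

Expand each term on the right of (M) by Lemma 4(b), using the word ${}^x\mathbf K\cap L$. The index sets $L^F/(L\cap{}^xM)^F$ assemble into $\mathcal S^F/M^F$. We get (5.2) with $({}^x\sigma)(sv)$ replaced by
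$$\big({}^*R^{{}^xM}_{L\cap{}^xM}\,{}^x\sigma\big)(sv).$$
These two values agree by Lemma 4(a), since $Z_{{}^xM}(s)^\circ\subset L$.

Since $5w^2\varepsilon<1$, Steps 2 and 3 together with (5.1) give $\Delta=0$.

### Descent to arbitrary $F$

Written in terms of kernels, (M) is the following identity of integers, for $l\in L^F$ and $m\in M^F$:

$$
|L^F||M^F|\sum_{g\in G^F}\Lambda_L^G(g,l)\Lambda_M^G(g,m)
=|G^F|\sum_{x\in\mathcal S^F}\ \sum_{c\in(L\cap{}^xM)^F}\Lambda^L_{L\cap{}^xM}(l,c)\,\Lambda^{{}^xM}_{L\cap{}^xM}({}^xm,c).
$$

Fix $l$ and $m$. For every large prime $d$, we have proved this identity with $F^d$ in place of $F$.

In that identity, $F$ permutes the indices $g$ and $(x,c)$, with orbits of size $1$ or $d$. It preserves the summands, because the functions $\Lambda$ are independent of the chosen words. Modulo $d$, only the $F$-fixed indices contribute. By Lemma 3, their summands are congruent to those for $F$. The group orders for $F^d$ and $F$ are congruent by the same orbit count.

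So the identity for $F$ holds modulo every large prime, and hence it holds. This proves Theorem A. ∎

**Proof of Corollary B.** Let $H\supset S_L$ be connected and $F$-stable. The nonzero weights defining the arrangement of $(H,L\cap H)$ restrict to nonzero weights of $S_L$ on $\operatorname{Lie}G$. So a convex $\lambda$ remains convex for $(H,L\cap H)$, with the same $\mu_i$. By Theorem A(3), all four maps in Corollary B equal the corrected maps, and Theorem A(2) applies. ∎

## 6. Two consequences

Call a class function on $L^F$ *cuspidal* if ${}^*R^L_{L'}$ kills it for every proper $F$-stable Levi subgroup $L'$ of $L$.

**Corollary C (cuspidal support).** *The functions $R_L^Gf$, with $f$ cuspidal, span the class functions on $G^F$. For cuspidal $f$ and $f'$,*
$$\langle R_L^Gf,R_M^Gf'\rangle=\frac1{|L^F|}\sum_{x\in G^F,\ {}^xM=L}\langle f,{}^xf'\rangle .$$

*Proof.* Spanning follows from transitivity by induction on $\dim G$. In (M), cuspidality kills every term with $L\ne{}^xM$. ∎

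The centralizer of a maximal torus has no proper Levi subgroup. So the Deligne–Lusztig orthogonality relations hold for $R^G_L$ in every connected linear algebraic group, for all maximal tori and all characters of their centralizers.

**Corollary D (independence of the level).** *Let $G\to\bar G$ be the quotient by a connected $F$-stable unipotent normal subgroup $Z$, and let $\bar L$ be the image of $L$. Then $R_L^G\circ\operatorname{Inf}=\operatorname{Inf}\circ R_{\bar L}^{\bar G}$.*

*Proof.* By Lang's theorem, $Z^F\backslash Y(\mathbf K)\to Y(\bar{\mathbf K})$ is an affine fibration with fibre $\prod(K_i\cap Z)$. Hence ${}^*R$ commutes with inflation. It also follows that $\operatorname{Inf}R_{\bar L}^{\bar G}f$ is the orthogonal projection of $R_L^G\operatorname{Inf}f$ onto the inflated functions.

The double cosets in (M) for $G$ and $\bar G$ correspond bijectively, since the Weyl groups agree. Formula (M) then shows that $R_L^G\operatorname{Inf}f$ and its projection have the same norm, so they are equal. ∎

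In the parahoric setting, the maps $R_L^G$ therefore define a single induction on smooth finite-dimensional virtual representations, independent of the truncation level.
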